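\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Jc}{J^{\rm cl}}
\newcommand{\ord}{{\rm ord}}

\title{Rationality of canonical heights characterizes\\ Latt\`es maps over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
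Let $k$ be an algebraically closed field of characteristic $0$, $K$ the function field of a smooth projective curve $S$ over $k$, and $f\in K(z)$ a rational map of degree $d\geq2$. We determine all $f$ for which every subvariety of every power $(\PP^1)^n$ has rational canonical height.

On points, the canonical height of Call and Silverman \cite{CS} is the limit $\hat h_f(x)=\lim d^{-m}h(f^m(x))$. Zhang \cite{Zh} extended it to subvarieties, with $f$ acting on each coordinate of $(\PP^1)^n$. The model for both constructions is the N\'eron--Tate height, and Yang \cite{Ya} proved that over a function field the N\'eron--Tate height of every subvariety of an abelian variety is rational.

This gives rationality for \emph{flexible Latt\`es maps}, the maps conjugate over $\overline K$ to one induced on $E/\{\pm1\}$ by $x\mapsto mx+b$, where $E$ is an elliptic curve and $2b=0$. Rationality also holds for \emph{isotrivial} maps, those conjugate over $\overline K$ to an element of $k(z)$. We prove that it fails for every other map.

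\begin{thm}\label{MT}
The following are equivalent.
\begin{enumerate}[\rm(1)]
\item The map $f$ is isotrivial or a flexible Latt\`es map.
\item For every $n$ and every closed subvariety $Z$ of $(\PP^1)^n$, the height $\hat h_f(Z)$ is rational.
\item The heights $\hat h_f(Z)$ of the hypersurfaces $Z\subset(\PP^1)^n$, $n\geq1$, generate a field of finite transcendence degree over $\QQ$.
\end{enumerate}
\end{thm}

In particular, every non-isotrivial polynomial, such as $z^2+t$, admits hypersurfaces of transcendental height.

The closest earlier work concerns points. For a polynomial, all points have rational height \cite{In}. DeMarco and Ghioca \cite{DG} asked whether this holds for all rational maps. They found irrational \emph{local} heights, at points of a completed field that are not known to be algebraic over $K$. DeMarco and Mavraki \cite{DM} proved rationality for points that lie in the Fatou set at every place. The question for points is not settled here. Theorem \ref{MT} settles the corresponding question for subvarieties. Hsia \cite{Hs} showed that a repelling periodic point obstructs the existence of a weak N\'eron model. Our proof shows that it obstructs rationality itself.

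We deduce Theorem \ref{MT} from the fact that the heights attached to a single map encode all Diophantine equations. Let $\cH_f\subset\mathbb R$ be the $\QQ$-span of $1$ and the heights of hypersurfaces. For $\Phi\in\ZZ[X_1,\ldots,X_s]$ and $q>1$, with $\NN=\{0,1,2,\ldots\}$, put
\[
\theta_\Phi(q)=\sum_{n\in\NN^s,\ \Phi(n)=0}q^{-(n_1+\cdots+n_s)}.
\]

\begin{thm}\label{UT}
Suppose that $f$ is neither isotrivial nor a flexible Latt\`es map. There are a power $q>1$ of $d$ and positive real numbers $W_1,W_2,\ldots$ such that $W_s\,\theta_\Phi(q)\in\cH_f$ for all $s\geq1$ and all $\Phi\in\ZZ[X_1,\ldots,X_s]$.
\end{thm}

\begin{cor}\label{H10}
Fix $f$ as in Theorem \ref{UT}, with $k=\overline\QQ$. No algorithm decides whether a given $\QQ$-linear combination of $1$ and heights of hypersurfaces is zero.
\end{cor}

These hypersurfaces lie in a large power of $\PP^1$, depending on $f$. Irrationality can already be seen in a small example.

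\begin{prop}\label{EX}
Let $K=k(t)$ and $f=z^2-t^2$. The hypersurface $3t^2(x_1-x_2)=(3t^2+1)(x_3-x_4)$ of $(\PP^1)^4$ has height $(477-5\sqrt3)/768$.
\end{prop}

Our normalization is the following. Let $\hat L$ be $\mathcal O(1)$ with the canonical adelic metric of $f$, and let $\hat L_n$ be the tensor product of its $n$ pullbacks to $(\PP^1)^n$. Then
\[
\hat h_f(Z)=\frac{\langle\hat L_n^{\dim Z+1}|Z\rangle}{(\dim Z+1)\deg_{L_n}(Z)}.
\]

As in \cite{Ya}, the proof starts from the induction formula of Chambert-Loir and Thuillier. It shows that $\cH_f$ contains the integrals of truncated valuations of rational functions against the canonical measure at one place. By McMullen's rigidity theorem, some place has a repelling periodic point, near which the measure is self-similar. We construct a rational function whose residue on the $n$th self-similar piece is the integer $n$. Polynomial equations in such residues select arbitrary Diophantine sets of pieces.

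The integer $n$ appears as the residue of $(u^n-1)/(u-1)$, where $u$ is a monomial in three multipliers with $0<|u-1|<1$. This way of recovering integers is modelled on Denef's work on Hilbert's tenth problem \cite{De}. The multipliers come from periodic points accumulating on a homoclinic orbit, as in Ji--Xie \cite{JX}.

The main difficulty is that the Julia set may have infinitely many branches of the same size, and all unwanted branches must be removed by finitely many inequalities. We do this with a finiteness theorem for ratios of branch directions. It rests on the stability theorem of DeMarco and Faber, on equidistribution, and on the unit equation.

Section \ref{CM} reduces Theorem \ref{UT} to the existence of an object that we call a counter, and proves Proposition \ref{EX}. Section \ref{JS} contains the finiteness theorem. Counters are constructed in section \ref{CT}, and the proofs are completed in section \ref{PF}.

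\section{Canonical measures}\label{CM}
This section expresses heights as integrals and explains which integrals we need. Conjugating or iterating $f$ does not change heights, and a finite extension of $K$ multiplies them by its degree. We make such changes freely. Galois conjugate subvarieties have equal heights, so it does not matter whether subvarieties are taken over $K$ or over $\overline K$.

\subsection{Basic properties}
For a place $w$ of $K$, let $\CC_w$ be the completed algebraic closure of $K_w$. Its residue field is $k$. Let $\mu_{n,w}=c_1(\hat L_n)_w^n/n!$ be the Chambert-Loir probability measure on the Berkovich space of $(\PP^1)^n$ over $\CC_w$ \cite{CL}. If $f$ has good reduction at $w$, it is the Dirac mass at the Gauss point. In general $\mu_{1,w}$ is the equilibrium measure, whose support is the Julia set $J_w$.

By \cite[Th\'eor\`eme 4.1]{CLT}, hypersurfaces have measure zero, and every non-zero rational function $Q$ on $(\PP^1)^n_K$ satisfies
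\begin{equation}\label{Mahler}
\langle\hat L_n^n|{\rm div}(Q)\rangle=-n!\sum_{w}\int\ord_w(Q)\,d\mu_{n,w}.
\end{equation}

A \emph{split iterate} is a map $T=(f^{m_1},\ldots,f^{m_n})$ with all $m_i\geq0$.

\begin{lem}\label{Meas}
\begin{enumerate}[\rm(1)]
\item The measure $\mu_{n,w}$ is symmetric, and its projection to any $r$ coordinates is $\mu_{r,w}$.
\item A split iterate $T$ satisfies $T^*\mu_{n,w}=\deg(T)\mu_{n,w}$. So if $T$ is an open immersion on $U$, it multiplies the measure of Borel subsets of $U$ by $\deg(T)$.
\item If the backward orbit $O$ of a point of $\PP^1(K)$ is infinite, the support of $\mu_{n,w}$ lies in the closure of $O^n$.
\item A product of open discs, each meeting $J_w$, has positive measure.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Theorem 1.1]{Gu}, the Galois orbits of any generic net of points with height tending to $0$ equidistribute to $\mu_{n,w}$. Such nets are preserved by permutations, by projections, and by any choice of preimages under $T$. Moreover $O^n$ contains such a net. This gives (1), (2) and (3).

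In (4), finitely many iterated images of each disc cover $J_w$. So finitely many images of the product under split iterates cover the support of $\mu_{n,w}$. By (2), the image of a null set is null.
\end{proof}

\subsection{Truncated valuations}
Fix a place $v$ and an embedding $\overline K\subset\CC_v$. We also write $v$ for a positive rational multiple of $\ord_v$, and choose $\varpi\in\overline K$ with $v(\varpi)=1$. Changing this multiple is called \emph{rescaling} $v$. Write $\mu_n=\mu_{n,v}$, $J=J_v$ and $\Jc=J\cap\PP^1(\CC_v)$.

For a finite set $\cR$ of rational functions on $(\PP^1)^n_{\overline K}$, define, away from their poles,
\[
\beta_\cR=\max\Bigl\{0,\ \min\bigl\{1,\ \min_{R\in\cR}v(R)\bigr\}\Bigr\}.
\]

\begin{lem}\label{Beta}
We have $\int\beta_\cR\,d\mu_n\in\cH_f$.
\end{lem}
\begin{proof}
Write $\cR=\{R_1,\ldots,R_m\}$, and enlarge $K$ so that $\varpi$ and the $R_i$ are defined over it. Let $\Sigma$ consist of $v$ and the places of bad reduction. Choose $\tau\in K$ with $v(\tau)=1$ which is a unit at the other places of $\Sigma$. Choose a point of $\PP^1(K)$ with infinite backward orbit $O$. All these data, including the points of $\Sigma$, are defined over a finitely generated field of constants $k_0\subset k$. Let $K_0\subset K$ be the corresponding function field.

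For a large prime $\ell>\max\{d,m\}$, the element $\gamma=2^{1/\ell}$ has degree $\ell$ over $k_0$. Put
\[
Q_0=1+\sum_{i=1}^m\gamma^iR_i,\qquad Q_1=\tau+\sum_{i=1}^m\gamma^iR_i.
\]
Let $w\in\Sigma$ and $x\in O^n$. The field $K_0(x)$ is obtained from $K_0$ by successive extensions of degree at most $d$. So its residue field at $w$ has degree prime to $\ell$ over $k_0$, and $1,\gamma,\ldots,\gamma^m$ are linearly independent over that residue field. Hence, if $x$ is not on a polar divisor, $\ord_wQ_0(x)$ and $\ord_wQ_1(x)$ equal the minima of the valuations of their terms.

By continuity and Lemma \ref{Meas}(3), the same holds $\mu_{n,w}$-almost everywhere. Thus, almost everywhere, $v(Q_1/Q_0)=\beta_\cR$, and $\ord_w(Q_1/Q_0)=0$ for the other $w\in\Sigma$. The places outside $\Sigma$ contribute an integer to (\ref{Mahler}). Applying that formula to $Q_1/Q_0$ proves the lemma.
\end{proof}

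\subsection{Counters}
A \emph{counter} on $(\PP^1)^r$ consists of a finite set $\cR$ of rational functions, a rational function $\nu$, a split iterate $T$ of degree greater than $1$, and disjoint Borel sets $\Omega_\alpha$ indexed by
\[
\alpha\in B=(b_1+\NN)\cup\cdots\cup(b_m+\NN)\subset k.
\]
Here $m\geq1$, the $b_i$ are distinct modulo $\ZZ$, and the functions are defined over $\overline K$. We require the following.
\begin{enumerate}[(C1)]
\item The function $\beta_\cR$ is positive on each $\Omega_\alpha$ and vanishes almost everywhere outside their union. Each $\Omega_\alpha$ contains a neighborhood of a point of $(\Jc)^r$.
\item We have $v(\nu-\alpha)\geq1$ almost everywhere on $\Omega_\alpha$.
\item The map $T$ is an open immersion on a product of open discs containing $\Omega_{\alpha+1}$. It maps $\Omega_{\alpha+1}$ onto $\Omega_\alpha$, and $\beta_\cR\circ T=\beta_\cR$ on $\Omega_{\alpha+1}$.
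\end{enumerate}

\begin{prop}\label{Count}
If a counter exists, the conclusion of Theorem \ref{UT} holds.
\end{prop}
\begin{proof}
Take $s$ copies of the counter on $(\PP^1)^{rs}$. Let $\cR_s$ be the union of the copies of $\cR$, and $\nu_1,\ldots,\nu_s$ the copies of $\nu$. For $\alpha\in B^s$, let $I(\alpha)$ be the integral of $\beta_{\cR_s}$ over the cell of points whose $l$th projection lies in $\Omega_{\alpha_l}$ for every $l$. By Lemma \ref{Meas}, (C1) and (C3), the function $I$ is positive and symmetric, and adding $1$ to one argument divides it by $D=\deg(T)$.

Let $P\in k[X_1,\ldots,X_s]$. By (C2), almost everywhere on the cell of $\alpha$, the valuation of $P(\nu_1,\ldots,\nu_s)$ is at least $1$ if $P(\alpha)=0$, and is $0$ otherwise. Adjoin finitely many such functions to $\cR_s$ and apply Lemma \ref{Beta}. We obtain
\begin{equation}\label{Constr}
\sum_{\alpha\in Y\cap B^s}I(\alpha)\in\cH_f
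\end{equation}
for every Zariski closed $Y\subset k^s$. By inclusion and exclusion, this holds for every constructible $Y$.

It remains to make the weights purely geometric. The stabilizer of $\{b_1,\ldots,b_m\}$ in $k/\ZZ$ is $\frac1M\ZZ/\ZZ$ for some divisor $M$ of $m$. Let $B'$ be the set of $a\in k$ with $a+b_i\in B$ for all $i$. For $a\in B'$, the tuple $(a+b_i)_i$ is a permutation of a tuple $(b_i+n_i)_i$ with $n_i\in\NN$ and $\sum n_i=ma$. So $B'\subset\frac1M\NN$. Also $B'$ contains $a_0+\frac1M\NN$ for some $a_0\in\NN$.

Use (\ref{Constr}) with $sm$ copies of the counter. Let $Y$ be the set of tuples $(a_l+b_i)_{l\leq s,\,i\leq m}$ such that
\[
a_l\notin\tfrac1M\NN\cap[0,a_0)\ \text{ for all }l,\qquad \Phi\bigl(M(a_1-a_0),\ldots,M(a_s-a_0)\bigr)=0.
\]
The points of $Y\cap B^{sm}$ correspond to the zeros of $\Phi$ in $\NN^s$. On them, $I$ equals $D^{-m(a_1+\cdots+a_s)}$ times a positive constant independent of $\Phi$. The proposition follows with $q=D^{m/M}$.
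\end{proof}

\subsection{An example}
\begin{proof}[Proof of Proposition \ref{EX}]
Let $Q=3t^2(x_1-x_2)-(3t^2+1)(x_3-x_4)$. Its polar divisors are invariant, so they have height $0$. The finite places contribute $0$ to (\ref{Mahler}). At $t=\infty$, put $s=1/(2t)$ and $x_i=tX_i$. Then the height is $\frac14(3-\int V\,d\mu_{4,\infty})$, where
\[
V=\ord_s\Bigl((X_1-X_2)-(1+\tfrac43s^2)(X_3-X_4)\Bigr).
\]

The inverse branches of $f$ are $X\mapsto\pm\sqrt{1+2sX}$. So the Julia set is coded by sequences of signs $(\epsilon_i)_{i\geq0}$, with
\[
X=\epsilon_0(1+\epsilon_1s+\cdots)\in\ZZ[\tfrac12][[s]].
\]
By Lemma \ref{Meas}(2), the signs of all four coordinates are independent and uniform.

The sequences $\epsilon,\epsilon'$ of $X_1,X_2$ first differ at the index $n$ with probability $2^{-n-1}$. One application of $f$ multiplies $X_1-X_2$ by $(X_1+X_2)/(2s)$. Hence
\[
X_1-X_2=2\sigma s^n(1+as+bs^2+\cdots),\qquad \sigma=\epsilon_0\cdots\epsilon_n,\qquad a=\frac{\epsilon_{n+1}+\epsilon'_{n+1}}2-\sum_{i=1}^{n-1}\epsilon_i,
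\]
with $b\in\ZZ[\frac12]$. Define $n',\sigma',a'$ in the same way for $X_3-X_4$. Since $\frac43\notin\ZZ[\frac12]$,
\[
V=\min\{n,n'\}+\mathbf 1_{(n,\sigma)=(n',\sigma')}+\mathbf 1_{(n,\sigma,a)=(n',\sigma',a')}.
\]
The first two terms have means $\frac13$ and $\frac16$. Given $n$, the sign $\sigma$ is independent of $a$. So the third term has mean
\[
\frac12\left(\frac14\cdot\frac38+\frac1{16}\sum_{m\geq0}16^{-m}\Bigl[\frac38\binom{2m}{m}+\frac18\binom{2m}{m+1}\Bigr]\right)=\frac1{64}+\frac{5\sqrt3}{192}.
\]
This gives the stated value.
\end{proof}

\section{Julia sets}\label{JS}
In this section we study the branches of $J$ that leave a fixed segment of the Berkovich line $\mathbf P$ over $\CC_v$. General references are \cite{BR,Be}.

\subsection{Directions}
A \emph{direction} at a type II point $x$ is a component of $\mathbf P\setminus\{x\}$. The directions at $x$ form a copy of $\PP^1(k)$, and $f$ induces a non-constant rational \emph{tangent map} to the directions at $f(x)$. A direction is either mapped onto its image direction, in which case it is \emph{good}, or mapped onto $\mathbf P$. All but finitely many directions at $x$ are good. On a good direction, $f$ is an analytic map between open discs, so it preserves inclusion of subdiscs.

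A \emph{Julia direction} is a direction meeting $J$. Its forward images cover all of $\mathbf P$ except at most two classical Fatou points. Call a type II point \emph{rich} if it has infinitely many Julia directions. Rich points belong to $J$, and their images are rich.

Since $f$ is defined over a discretely valued field of residue characteristic $0$, two results of DeMarco and Faber \cite[Proposition 3.9 and Theorem D]{DF} apply.
\begin{enumerate}[(DF1)]
\item Every type II point of $J$ is preperiodic.
\item Every finite set of type II points lies in a finite set $\Gamma$ of type II points with the following property. For each $\gamma\in\Gamma$, either $f(\gamma)\in\Gamma$, or $f(\gamma)$ lies in a component of $\mathbf P\setminus\Gamma$ whose forward images all avoid $\Gamma$. Such a component is disjoint from $J$.
\end{enumerate}

Suppose that a type II point $x$ lies on the axis $(0,\infty)$ of a chosen coordinate. Let $A_x\subset k^*$ be the set of Julia directions at $x$ other than $0$ and $\infty$. It is well defined up to scaling. By a \emph{segment} we mean a compact segment with type II endpoints on the axis of a chosen coordinate.

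\subsection{Finite trees}
\begin{lem}\label{Tree}
\begin{enumerate}[\rm(1)]
\item Let $I$ be a segment. There are finitely many type II points $\xi$, each on the axis of a chosen coordinate, such that every non-empty $A_x$ with $x\in I$ has the form
\[
A_x=\{a\in k^*:Ca^M\in A_\xi\},\qquad C\in k^*,\quad M\in\ZZ\setminus\{0\}.
\]
Each pair $(\xi,M)$ is used for only finitely many $x$.
\item There are only finitely many rich periodic points.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cT_0$ be the convex hull of the preimage of one type II point. Every direction disjoint from $\cT_0$ is good. The image $f(\cT_0)$ lies in the hull of finitely many type II points. Choose $\Gamma$ as in (DF2) whose hull $\cT$ contains $I$, $\cT_0$ and $f(\cT_0)$. Let $\cT^+$ be the hull of $\Gamma\cup f(\Gamma)$.

The tree $\cT$ is the union of $\cT_0$ and the arcs $[\gamma,\gamma']$, where $\gamma\in\Gamma$ and $\gamma'$ is its retraction to $\cT_0$. The arc $[\gamma,\gamma')$ lies in a good direction, so it maps onto $[f(\gamma),f(\gamma'))$. Thus $f(\cT)\subset\cT^+$. A component of $\mathbf P\setminus\cT$ that meets $\cT^+$ contains a point of $f(\Gamma)\setminus\Gamma$. By (DF2),
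\begin{equation}\label{Fatou}
\text{every component of $\mathbf P\setminus\cT$ that meets $\cT^+$ is disjoint from $J$.}
\end{equation}

Let $V^+$ be the set of endpoints and branch points of $I$, $\cT$ and $\cT^+$. For each edge of $\cT^+\setminus V^+$, fix a coordinate whose axis contains it. Let $V=\cT\cap(V^+\cup f^{-1}(V^+))$. Each edge of $\cT\setminus V$, with coordinate $z$, maps into one edge of $\cT^+\setminus V^+$, with coordinate $z'$. After adding finitely many type II points to $V$, we may assume that $z'\circ f$ has no zero or pole on the corresponding annulus. On that annulus
\[
z'\circ f=\kappa z^m(1+\varepsilon),\qquad|\varepsilon|<1,
\]
and $m\neq0$ because $f$ is not constant on the edge.

Let $x\in\cT\setminus V$ be of type II with $A_x\neq\emptyset$. The tangent map at $x$ is a monomial of exponent $m$, and the directions in $k^*$ are good. So $A_x$ is the full preimage of $A_{f(x)}$, and $f(x)\in\cT$ by (\ref{Fatou}). The orbit of $x$ must reach $V$, for otherwise the images of a Julia direction would never meet $\cT$. Let $\xi$ be its first point in $V$. Composing the monomials gives the formula for $A_x$.

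The finitely many numbers $v(\kappa)$, and the valuations of the coordinates at the points of $V$, lie in $\frac1{M_0}\ZZ$ for some $M_0$. So the valuation of $z$ at $x$ lies in $\frac1{MM_0}\ZZ$. This leaves finitely many $x$ for each $M$. For $x\in I\cap V$, take $\xi=x$ with the coordinate of $I$, and $M=1$. This proves (1).

The same argument shows that a rich cycle meeting $\cT$ meets $V$. Suppose that a rich cycle avoids $\cT$. It then avoids $\cT^+$ by (\ref{Fatou}). Let $x$ be one of its points, lying in a component $U$ of $\mathbf P\setminus\cT$. A direction at $x$ that avoids $\cT$ is a subdisc of the good direction $U$. Its image is a direction at $f(x)$ that does not contain $f(\partial U)\in\cT^+$, and so avoids $\cT$ again. By induction it is not a Julia direction. This contradicts richness and proves (2).
\end{proof}

In (1) we have $\#A_x=|M|\cdot\#A_\xi$. Therefore
\begin{equation}\label{Bounded}
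\sup_{x\in I}\#A_x<\infty\quad\Longrightarrow\quad\sum_{x\in I}\#A_x<\infty.
\end{equation}

\subsection{Ratios of directions}
Choose a point in each rich cycle. Let $g$ be the tangent map there of the first return map, and $E$ the finite set of directions that are not good for the return map. Every Julia direction lies in $\bigcup_{n\geq0}g^{-n}(E)$. So $g$ does not have finite order, and in a suitable coordinate one of the following holds:
\[
\deg g\geq2;\qquad g(a)=\omega a\ \text{ with $\omega$ not a root of unity};\qquad g(a)=a-1.
\]
In the last case we speak of a \emph{translation cycle}.

In the second case, let $\Lambda\subset k^*$ be the group generated by $\omega$ and $E\cap k^*$. Let $G$ be the group of elements of $k^*$ having a non-zero power in the product of these groups $\Lambda$. It contains the roots of unity, and it has finite rank by Lemma \ref{Tree}(2).

We use the unit equation theorem \cite{ESS}: a homogeneous linear equation over $k$ has, up to scaling, only finitely many solutions in a subgroup of $k^*$ of finite rank for which no proper subsum vanishes.

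\begin{prop}\label{Ratio}
Assume that there is no translation cycle. Let $I$ be a segment and $c\in k^*\setminus G$. Then only finitely many pairs $(x,a)$ satisfy $x\in I$ and $a,ca\in A_x$.
\end{prop}
\begin{proof}
By Lemma \ref{Tree}(1), it suffices to show for each $\xi$ that
\[
\Pi=\{(M,a):M\in\ZZ\setminus\{0\},\ a\in A_\xi,\ c^Ma\in A_\xi\}
\]
is finite. Since $c$ is not a root of unity, the pair $(a,c^Ma)$ determines $M$. So we may assume that $\xi$ is rich. By (DF1), an iterate of $f$ sends $\xi$ to the chosen point of a rich cycle. Let $\phi$ be its tangent map. Then $\phi$ sends all but finitely many elements of $A_\xi$ into $O=\bigcup_n g^{-n}(E)$.

\medskip\noindent\emph{Case 1: $\deg g\geq2$.} Enlarge $E$ so that $\phi(A_\xi)\subset O$. We show that only finitely many pairs $(a,c^Ma)$ with $M\neq0$ have both entries in $\phi^{-1}(O)\cap k^*$.

Suppose first that $g,\phi,E,c$ are defined over a number field. The set $\phi^{-1}(O)$ has bounded Weil height, so $M$ is bounded. Suppose that one $M$ occurs with infinitely many $a$. Along a sequence of distinct such $a$, the canonical heights $\hat h_g(\phi(a))$ and $\hat h_g(\phi(c^Ma))$ tend to $0$. Apply the equidistribution theorem for small points \cite[Theorem 3.1]{Yu} to the two corresponding pullbacks of the canonically metrized line bundle of $g$. At every place, the pullback by $\phi$ of the equilibrium measure of $g$ is then invariant under multiplication by $c^M$. At a place with $|c|\neq1$, it must be supported on $\{0,\infty\}$. This is impossible, since it has no atoms at classical points.

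We reduce the general case to this one. Enlarge $E$ so that, with each periodic point, it contains the cycle and its immediate preimages. Let $E_0$ be the set of non-periodic points of $E$. Every point of $O\setminus E$ is sent into $E_0$ by an iterate of $g$.

Take a finitely generated ring $R\subset k$ containing $c^{\pm1}$, such that $g$ and $\phi$ are endomorphisms of $\PP^1_R$ and $E\subset\PP^1(R)$. It embeds in some $\ZZ_p$ \cite{Ca}. By the implicit function theorem, the specializations $R\to\ZZ_p\cap\overline\QQ$ are Zariski dense. Roots of unity in $\ZZ_p$ have bounded order. Periodic points in $\PP^1(\QQ_p)$ of maps with good reduction have period bounded in terms of $p$ \cite[Theorems 2.21 and 2.28]{Si}. So we can specialize in such a way that $c$ does not become a root of unity and no point of $E_0$ becomes periodic.

Extend this specialization to a place of $k$ with values in $\overline\QQ$. Two points sent to the same element of $E_0$ by different iterates of $g$ have different specializations. Hence specialization is finite-to-one on $\phi^{-1}(O)$, and the number field case applies.

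\medskip\noindent\emph{Case 2: $g(a)=\omega a$.} There is a finite set $Y\supset\phi^{-1}(\phi(\{0,\infty\}))$ with $\phi(A_\xi\setminus Y)\subset\Lambda$.

Fix a polynomial $P(C,y,y')$. We claim that only finitely many $M$ admit $y,y'\in\Lambda$ with
\[
P(c^M,y,y')=0,\qquad P(\,\cdot\,,y,y')\neq0.
\]
Split the sum of the monomials into minimal vanishing subsums. One of them involves two different powers $C^i$ and $C^{i'}$. By the unit equation theorem, $c^{M(i-i')}$ lies in a fixed finite union of cosets of $\Lambda$. Since $c$ has infinite order modulo $\Lambda$, the claim follows.

Write $\phi=\phi_1/\phi_2$ in lowest terms. If neither $a$ nor $c^Ma$ lies in $Y$, apply the claim to the resultant in $z$ of $\phi_1(z)-y\phi_2(z)$ and $\phi_1(Cz)-y'\phi_2(Cz)$. It is non-zero as a polynomial in $C$, because the fibers of $\phi$ over $y$ and $y'$ avoid $0$ and $\infty$. If only $a$ lies in $Y$, apply the claim to $\phi_1(Ca)-y\phi_2(Ca)$. The case where only $c^Ma$ lies in $Y$ is symmetric, and finitely many pairs have both entries in $Y$. So $M$ is bounded on $\Pi$.

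Suppose that one $M$ occurs with infinitely many $a$, and put $C=c^M$. The curve parametrized by $(\phi(z),\phi(Cz))$ has infinitely many points in $\Lambda^2$. By Lang's theorem \cite[Chapter 8]{La}, it is a translate of a subtorus. So $\phi(Cz)^i$ is a constant multiple of $\phi(z)^{i'}$ for some non-zero integers $i,i'$. The set of zeros and poles of $\phi$ is then invariant under multiplication by $C$, so $\phi$ is a monomial. Hence $\phi(Ca)/\phi(a)\in\Lambda$ is a non-zero power of $c$, contrary to $c\notin G$.
\end{proof}

\section{Construction of counters}\label{CT}
The aim of this section is the following result.

\begin{prop}\label{Exist}
Suppose that $f$ has a fixed point $p\in\PP^1(K)$ which is repelling at $v$ and is not in the forward orbit of a critical point. Then, after rescaling $v$, a counter exists.
\end{prop}

We assume the hypothesis throughout the section, and take $p\neq\infty$. The backward orbit of $p$ lies in $\Jc$ and meets every Julia direction. By Lemma \ref{Meas}(3), the support of $\mu_n$ lies in the closure of $(\Jc)^n$.

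\subsection{Translation cycles}
Suppose first that there is a translation cycle. Choose a coordinate $z$ over $\overline K$ in which the chosen point $\xi$ is the Gauss point and the return map is $F=z-1+\varepsilon(z)$, where $\varepsilon$ has Gauss norm less than $1$. Write $D_\alpha$ for the direction $\alpha\in\PP^1(k)$.

Let $E\subset k$ be the finite set of $\alpha$ such that $D_\alpha$ contains a pole of $\varepsilon$. For $\alpha\in k\setminus E$, the map $F\colon D_\alpha\to D_{\alpha-1}$ is an isomorphism. So $D_\alpha$ avoids $J$ for $\alpha\in k\setminus(E+\NN)$. It follows that the Julia directions in $k$ form a disjoint union $B\cup Y$, where $Y$ is finite and $B=\bigcup_{i=1}^m(b_i+\NN)$ avoids $E$, with the $b_i$ distinct modulo $\ZZ$. Since $\xi$ is rich, $m\geq1$.

In every direction, a thin annulus adjacent to $\xi$ avoids $J$. Indeed, for $\alpha\in k$ it is sent by an iterate into a disc $D_{\alpha-n}$ that avoids $J$, and for $\alpha=\infty$ it is invariant. After rescaling $v$, we may therefore assume that
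\[
v(z)\leq-1\ \text{ on }J\cap D_\infty,\qquad v(z-\alpha)\geq1\ \text{ on }J\cap D_\alpha\quad(\alpha\in Y\cup\{b_1,\ldots,b_m\}),
\]
and that $v(\varepsilon)\geq1$ on $D_\alpha$ for all $\alpha\in B$. By induction, $v(z-\alpha)\geq1$ on $J\cap D_\alpha$ for all $\alpha\in B$.

Take
\[
\cR=\{\varpi z\}\cup\{\varpi/(z-\alpha):\alpha\in Y\},\qquad\nu=z,\qquad T=F,\qquad\Omega_\alpha=D_\alpha.
\]
Then $\beta_\cR=1$ on $D_\alpha$ for $\alpha\in B$, and $\beta_\cR=0$ on the rest of $J\setminus\{\xi\}$. As $J$ is not a point, $\mu_1$ has no atoms \cite[Corollary 10.47]{BR}. So these data form a counter.

For the rest of the section we assume that there is no translation cycle.

\subsection{Rigid periodic points}
Write $\fm_j=\{x\in\CC_v:v(x)>j\}$ and $\fm=\fm_0$. Consider a repelling fixed point of an iterate $f^N$, with multiplier $\lambda$. It has a \emph{linearizer} $\psi$, a meromorphic function on the affine line which sends $0$ to the fixed point and satisfies $\psi'(0)\neq0$ and $\psi(\lambda z)=f^N(\psi(z))$. The set
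\[
\cJ=\psi^{-1}(\Jc)\setminus\{0\}
\]
is non-empty and invariant under $\lambda^\ZZ$. On a small disc around $0$, the map $\psi$ is an isomorphism onto a disc, and its tangent maps are affine. So Proposition \ref{Ratio} and (\ref{Bounded}) can be applied there in the linearizing coordinate.

We call the point \emph{rigid} if $\psi$ can be normalized so that $1\in\cJ$ and, for some $w\in\cJ$ with $|w|=1$, the set
\[
\Theta=\bigl\{y\in\CC_v^*/\lambda^\ZZ(1+\fm):\ y(1+\fm)\text{ and }wy(1+\fm)\text{ both meet }\cJ\bigr\}
\]
is finite. The classes $y$ correspond to the directions leaving a fundamental segment of the axis. So there are two sufficient conditions for rigidity.
\begin{enumerate}[(R1)]
\item The number of Julia directions at type II points near the periodic point is bounded. Here we use (\ref{Bounded}) and $w=1$.
\item The ratio of two points of $\cJ$ is a unit with residue outside $G$. Here we use Proposition \ref{Ratio}.
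\end{enumerate}

\begin{lem}\label{Three}
There are rigid repelling fixed points $p_i\neq\infty$ of iterates $f^{N_i}$, $i=1,2,3$, whose multipliers satisfy $0<|u-1|<1$ for $u=\lambda_1\lambda_3/\lambda_2^2$.
\end{lem}
\begin{proof}
Let $\lambda$ and $\psi$ be the multiplier and a linearizer of $p$. Let $D$ be an open disc around $0$ on which $\psi$ is injective and has no pole. We first choose $z_0\in D\setminus\{0\}$ and $m_0$ with $f^{m_0}(\psi(z_0))=p$.

If the number of Julia directions at points of $\psi(D)$ is bounded, any such $z_0$ will do. Suppose it is unbounded. The equation $x+y=1$ has finitely many solutions in $G$. So some type II point of $D$ has three directions $a_0,a_1,a_2\in k$ that meet $\psi^{-1}(J)$ and satisfy
\[
\frac{a_2-a_0}{a_1-a_0}\notin G.
\]
In this case choose $z_0$ in the direction $a_0$, and points $y_1,y_2\in\psi^{-1}(\Jc)$ in the directions $a_1,a_2$.

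Since $p$ is not postcritical, $\psi$ is unramified at $\lambda^{m_0}z_0$, where its value is $p$. So there is an injective analytic map $\eta$ on a smaller open disc $D'$ around $0$ with $\psi\circ\eta=\psi$ and $\eta(0)=\lambda^{m_0}z_0\neq0$.

The map $\eta$ is not affine. Otherwise $\psi$ would be invariant under the affine maps $\eta(z)$ and $\lambda\eta(z/\lambda)$, hence under translation by $b=(\lambda-1)\eta(0)$. Then $\psi-p$ would vanish on the infinite bounded set $\ZZ b$, which is impossible.

For large $m$, the map $\eta_m=\lambda^{-m}\eta$ contracts $D'$ into itself. Its fixed point $z_m$ satisfies $\lambda^{m-m_0}z_m\to z_0$. From $f^m\circ\psi\circ\eta_m=\psi$ we see that $\psi(z_m)$ is a repelling fixed point of $f^m$ with multiplier $\lambda^m/\eta'(z_m)$. Take the three points with indices $m,m+1,m+2$. Then
\[
u=\frac{\eta'(z_{m+1})^2}{\eta'(z_m)\,\eta'(z_{m+2})}.
\]
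Write $\eta'(z)=\eta'(0)(1+\delta z^l+\cdots)$ with $\delta\neq0$ and $l\geq1$. For large $m$ we get $|u-1|=|\delta z_m^l|\in(0,1)$.

It remains to check rigidity. In the bounded case (R1) applies. In the other case, let $\varphi_m$ be the Koenigs coordinate of $\eta_m$ at $z_m$. It is injective on $D'$, and $\psi\circ\varphi_m^{-1}$ is the restriction of a linearizer of $\psi(z_m)$. An injective analytic map of an open disc preserves ratios of differences modulo $1+\fm$. So for large $m$, the ratio $\varphi_m(\lambda^{m_0-m}y_2)/\varphi_m(\lambda^{m_0-m}y_1)$ has residue $(a_2-a_0)/(a_1-a_0)$, and (R2) applies.
\end{proof}

The next lemma removes the unwanted branches.

\begin{lem}\label{Pin}
Consider a rigid point, with $\lambda,\cJ,w$ as above. There is an integer $e\geq1$ such that for every rational $j>0$ there are integers $c,r\geq1$ with the following property. If $y_0,\ldots,y_r,y'_0,\ldots,y'_r\in\cJ$ satisfy
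\[
y_l\in y_0^{c^l}(1+\fm_j),\qquad y'_l\in wy_l(1+\fm)\qquad(0\leq l\leq r),
\]
then $y_0^e\in\lambda^\ZZ(1+\fm_j)$.
\end{lem}
\begin{proof}
Let $e$ be a common multiple of the orders of the torsion elements of $\Theta$. As $G$ has finite rank, there is a prime $c\equiv1\pmod e$ outside $G$. Take $r\geq\#\Theta$.

The classes of $y_0^{c^l}$, $0\leq l\leq r$, lie in $\Theta$, so two of them coincide. Thus the class of $y_0$ is torsion, and $e$ kills it. The group $1+\fm$ is divisible, so
\[
y_0=\tau(1+\delta),\qquad\tau^e\in\lambda^\ZZ,\quad\delta\in\fm.
\]
Since $\tau^c\in\tau\lambda^\ZZ$, each disc $\tau(1+\delta)^{c^l}(1+\fm_j)$ meets $\cJ$. In this statement we may multiply $\tau$ by a power of $\lambda$. So we may assume that $\tau$ belongs to a fixed finite set of points close to $0$.

Suppose that $v(\delta)\leq j$. Consider the type II point with center $\tau$ and radius $|\tau\delta|$. In the coordinate $(z-\tau)/(\tau\delta)$, its directions $1,c,\ldots,c^r$ all meet $\cJ$. This gives $r$ pairs as in Proposition \ref{Ratio} on the segment $0\leq v((z-\tau)/\tau)\leq j$ of the axis $(\tau,\infty)$. These finitely many segments do not depend on $r$. For large $r$ this is a contradiction, so $\delta\in\fm_j$.
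\end{proof}

\subsection{Counting with three multipliers}
We now finish the proof of Proposition \ref{Exist}. Take $p_i,N_i,\lambda_i,u$ from Lemma \ref{Three}. Let $\psi_i$ and $w_i$ be as in the definition of rigidity, and let $\bar w_i\in k^*$ be the residue of $w_i$. Let $e$ be a common multiple of the three integers given by Lemma \ref{Pin}. Rescale $v$ so that $v(u-1)$ is an integer and each $\ell_i=-v(\lambda_i)$ is an integer multiple of $e$. Put $j=v(u-1)+1$, and take $c_i,r_i$ from Lemma \ref{Pin}.

Write $A\approx A'$ if $v(A/A'-1)\geq j+1$. Choose $\kappa_i\in\overline K$ with $\kappa_i\approx\psi_i'(0)$, and use the coordinate $X=(x-p_i)/\kappa_i$ near $p_i$. There is an integer $\rho\geq0$ with the following two properties for each $i$. On the disc $v(X)>\rho$, the local inverse of $\psi_i$ is defined and $X\approx\psi_i^{-1}(x)$. For all $m\geq0$, we have an isomorphism
\begin{equation}\label{Lin}
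f^{mN_i}\colon\{v(X)>\rho+m\ell_i\}\longrightarrow\{v(X)>\rho\},\qquad X\circ f^{mN_i}\approx\lambda_i^mX.
\end{equation}

For $i=1,2,3$ and $0\leq l\leq r_i$, take two copies of $\PP^1$ with such coordinates $X_{i,l}$ and $X'_{i,l}$ at $p_i$. Let $T$ act on both by $f^{c_i^lN_i}$. We work on the open set of full measure where all coordinates are finite and non-zero. Put $X_i=X_{i,0}$ and $\alpha_0=\rho+1$. Let $\cR$ consist of the functions
\begin{align}
&\varpi^{-j}\Bigl(\frac{X_{i,l}}{X_i^{c_i^l}}-1\Bigr)\quad(1\leq l\leq r_i),&&\frac{X'_{i,l}}{\bar w_iX_{i,l}}-1\quad(0\leq l\leq r_i),\label{Fa}\\
&\varpi^{1-\alpha_0\ell_i}X_i,&&\varpi\bigl(X_1^{\ell_i}/X_i^{\ell_1}\bigr)^{\pm1},\label{Fb}
\end{align}
for $i=1,2,3$. Define
\[
\nu=\frac{\bigl(X_2^2/(X_1X_3)\bigr)^e-1}{e(u-1)}.
\]
For $\alpha\in\alpha_0+\frac1e\NN$, let $\Omega_\alpha$ be the set where $\beta_\cR>0$ and $v(X_i)=\alpha\ell_i$ for all $i$. A \emph{Julia tuple} is a point with all coordinates in $\Jc$. Let $B$ be the set of $\alpha$ for which $\Omega_\alpha$ contains a Julia tuple. For $\alpha\in B$, the set $\Omega_\alpha$ contains a neighborhood of that tuple.

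We first check (C3). On $\Omega_\alpha$, both $X_{i,l}$ and $X'_{i,l}$ have valuation $c_i^l\alpha\ell_i$. By (\ref{Lin}), $T$ is an isomorphism from a product of discs containing $\Omega_{\alpha+1}$ to one containing $\Omega_\alpha$. It multiplies the quotients in (\ref{Fa}) by factors $\approx1$. So it preserves the valuations of the functions (\ref{Fa}), truncated to $[0,1]$. The functions (\ref{Fb}) have valuation at least $1$ wherever $v(X_i)=\alpha\ell_i$ for all $i$ with $\alpha\geq\alpha_0$. This proves (C3).

As $J$ is completely invariant, membership of $\alpha$ in $B$ depends only on its class modulo $\ZZ$. Moreover $\alpha_0\in B$, as shown by the tuple with entries $\psi_i(\lambda_i^{-\alpha_0c_i^l})$ and $\psi_i(w_i\lambda_i^{-\alpha_0c_i^l})$. So $B$ has the required form.

Now take a Julia tuple with $\beta_\cR>0$. All its coordinates have valuation greater than $\rho$. By (\ref{Fa}) and Lemma \ref{Pin},
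\[
X_i^e\in\lambda_i^{-n_i}(1+\fm_j)\qquad\text{for some }n_i\in\ZZ.
\]
In particular $v(X_i)=n_i\ell_i/e$ is an integer. The functions (\ref{Fb}) thus have positive integer valuations. This forces $n_1=n_2=n_3=e\alpha$ with $\alpha\geq\alpha_0$. So the tuple lies in $\Omega_\alpha$, and
\[
\bigl(X_2^2/(X_1X_3)\bigr)^e\in u^{e\alpha}(1+\fm_j).
\]
Since $u^{e\alpha}-1\equiv e\alpha(u-1)$ modulo $(u-1)^2$, we obtain $v(\nu-\alpha)\geq1$.

The set $\{\beta_\cR>0\}$ is open. So each of its points in the support of the measure is a limit of Julia tuples with $\beta_\cR>0$. The union over $\alpha\in B$ of the sets
\[
\{v(X_i)=\alpha\ell_i\text{ for all }i,\ \ v(\nu-\alpha)\geq1\}
\]
is a locally finite union of closed sets, and it contains all these tuples. Hence it contains almost every point with $\beta_\cR>0$. This proves (C1) and (C2), and with them Proposition \ref{Exist}.\qed

\section{Proof of the main theorem}\label{PF}
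\begin{proof}[Proof of Theorem \ref{UT}]
We claim that infinitely many cycles of $f$ have non-constant multiplier. To check this, we may descend to a countable algebraically closed field of constants and embed it in $\CC$. Suppose that almost all multipliers are constant. At most $2d-2$ cycles have a constant multiplier of modulus less than $1$. So the periods of the attracting cycles in the resulting complex algebraic family are bounded. By McMullen's theorem \cite[Theorem 2.2]{Mc}, such a family is isotrivial or consists of flexible Lattès maps. This proves the claim.

Only finitely many cycles meet the forward orbit of a critical point. Choose another cycle with non-constant multiplier. After extending $K$ and iterating $f$, we obtain a fixed point $p\in\PP^1(K)$ that is not postcritical and whose multiplier has a pole at some place $v$. Propositions \ref{Exist} and \ref{Count} complete the proof.
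\end{proof}

\begin{proof}[Proof of Corollary \ref{H10}]
Fix a counter for $f$. Its algebraic data are finite and independent of $\Phi$. The constructions in Proposition \ref{Count} and Lemma \ref{Beta} are then effective in $\Phi$, including the integer contributed by the places outside $\Sigma$. They express $W_s\theta_\Phi(q)$ as an explicit $\QQ$-linear combination of $1$ and heights of hypersurfaces. This number vanishes exactly when $\Phi$ has no zero in $\NN^s$, which is undecidable by Matiyasevich's theorem \cite{Ma}.
\end{proof}

Finally we need algebraically independent values of $\theta_\Phi$. Put $\epsilon=3+2\sqrt2$ and $x_n+y_n\sqrt2=\epsilon^n$. The pairs $(x_n,y_n)$, $n\geq0$, are the solutions of $x^2-2y^2=1$ in $\NN^2$. Let $u_n=x_n+y_n$. For $j\geq1$, the number
\[
\vartheta_j=\sum_{n\geq0}q^{-ju_n}
\]
equals $\theta_\Phi(q)$ for $\Phi=(x^2-2y^2-1)^2+(z-(j-1)(x+y))^2$. Results like the next lemma are known through Mahler's method \cite{Ta}. We give a direct proof by the gap argument of \cite{Kn}.

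\begin{lem}\label{Indep}
For an integer $q\geq2$, the numbers $\vartheta_1,\vartheta_2,\ldots$ are algebraically independent.
\end{lem}
\begin{proof}
Suppose that $P(\vartheta_1,\ldots,\vartheta_r)=0$, where $P$ has integer coefficients and degree $D\geq1$, and contains the monomial $X_{j_1}\cdots X_{j_D}$. Expanding gives $\sum_mc(m)q^{-m}=0$ with integers $c(m)=O(\log^D(m+2))$. Here $c(m)=0$ unless $m$ is a sum of at most $D$ terms $ju_l$ with $j\leq r$.

Put $m_n=\sum_{i=1}^Dj_iu_{in}$. We claim that for large $n$, any such sum within distance $n$ of $m_n$ has the same terms as $m_n$. Take a sequence of counterexamples. After passing to a subsequence, the coefficients are fixed, and the difference of any two indices in the two sums is constant or tends to $\pm\infty$. Group the terms of the difference of the two sums into clusters with constant index differences.

We have $u_l={\rm Tr}(\gamma\epsilon^l)$ with $\gamma=(2+\sqrt2)/4$. So each cluster has total ${\rm Tr}(\gamma\sigma\epsilon^l)$, where $l$ is its least index and $\sigma\in\ZZ[\epsilon]$ is fixed. The whole difference is at most $n$ in absolute value, so every cluster with $\sigma\neq0$ has $l=O(\log n)$. Hence $\sigma=0$ for each of the $D$ distinct clusters containing the terms $j_iu_{in}$. Each of these contains a term of the other sum, and therefore exactly one. The relation $\sigma=0$ then reads $j\epsilon^a=j_i$, which forces $a=0$ and $j=j_i$. This proves the claim.

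Thus, for large $n$, the integer $c(m_n)=c_0$ is non-zero and independent of $n$, and $c(m)=0$ for $0<|m-m_n|\leq n$. Multiplying the relation by $q^{m_n-n}$ shows that $c_0q^{-n}+O(n^Dq^{-2n})$ is an integer. This is impossible for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
Suppose that $f$ is isotrivial. After a finite extension and a conjugation, $\hat L$ comes from the model $\PP^1\times S$. The numerators of the heights are then intersection numbers on $(\PP^1)^n\times S$, so (2) holds.

Suppose that $f$ is a flexible Latt\`es map, induced by $\varphi(x)=mx+b$ through $\pi\colon E\to\PP^1$. Since $[2]\circ\varphi=[2m]$, the N\'eron--Tate metric on the symmetric ample bundle $\pi^*\mathcal O(1)$ is canonical for $\varphi$. By uniqueness it agrees with $\pi^*\hat L$ as an adelic $\QQ$-line bundle. By the projection formula, $\hat h_f(Z)$ is the N\'eron--Tate height of any subvariety of $E^n$ mapping onto $Z$. This is rational by \cite[Theorem 1.1]{Ya}. So (1) implies (2), and clearly (2) implies (3).

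If (1) fails, Theorem \ref{UT} gives $W_3\vartheta_j\in\cH_f$ for all $j$. Taking $\Phi=0$ also gives $W_3\in\cH_f$. So the field generated by the heights of hypersurfaces contains every $\vartheta_j$. By Lemma \ref{Indep} it has infinite transcendence degree, and (3) fails.
\end{proof}

\end{document}
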